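\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{BS}{Theorem (Boas--Straube)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{O(h^\infty)}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Sz}{\mathcal S}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Convex domains of arbitrary type]{The Szeg\H{o} kernel and the $\bar\partial$-Neumann problem on convex domains of arbitrary type}
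\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove pointwise bounds for the Szeg\H{o} and Bergman kernels, and for all their derivatives, on every smoothly bounded convex domain in $\C^n$. There is no finite type hypothesis, and the boundary may contain analytic discs. The bounds are of McNeal--Stein type, with an arbitrarily small loss in the exponent. We also show that the Szeg\H{o} projection, and in every form degree the Bergman projection, the canonical solution operator and the $\db$-Neumann operator, map $W^{s,p}$ to $W^{s-\eps,p}$ for $1\le p\le\infty$. This includes the H\"older spaces. Any gain of derivatives that the $\db$-Neumann problem has in $L^2$ persists, up to $\eps$, for all $p$. The loss cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

Pointwise bounds for the Szeg\H{o} and Bergman kernels, and the H\"older estimates that accompany them, are usually tied to a finite type condition or to a special form of the boundary. We show that on smooth convex domains neither is needed if one accepts an arbitrarily small loss. The same is true of the H\"older and $L^p$ Sobolev theory of the $\db$-Neumann problem. The proof combines $L^2$ estimates with convex geometry.

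\subsection{Background}

Throughout, $\Omega\subset\C^n$, $n\ge2$, is a bounded convex domain with $C^\infty$ boundary, and $0\in\Omega$. We fix a smooth convex defining function $\rho$ on $\C^n$. To be specific, $\rho+1$ is the Minkowski functional of $\Omega$ composed with a smooth convex function that is constant near $0$ and is the identity on $[\frac12,\infty)$. For $z\in\C^n$ and $h>0$ let
$$B(z,h)=\{v\in\C^n\,:\,\rho(z+\zeta v)\le\rho(z)+h\ \text{ for all }\zeta\in\C,\ |\zeta|\le1\}.$$
This is the unit ball of a complex norm $\|\cdot\|_{z,h}$, and we write $|B(z,h)|$ for its volume. In the finite type case $z+B(z,h)$ is comparable to McNeal's polydisc \cite{Mc94}.

Let $\Sz$ be the Szeg\H{o} projection for surface measure on $\partial\Omega$, and let $S$ and $K$ be the Szeg\H{o} and Bergman kernels. On $(0,q)$-forms, with the Euclidean metric, let $P_q$ be the orthogonal projection onto $\ker\db$. For $q\ge1$ let $N_q$ be the $\db$-Neumann operator and $T_q=\db^*N_q$ the canonical solution operator. We use the Sobolev--Slobodeckij spaces $W^{s,p}$, so that $W^{s,\infty}$ is the H\"older space $C^s$ when $s$ is not an integer. Sums over $h$ always run over $h=\frac12,\frac14,\frac18,\ldots$

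\begin{mthm}
Let $\Omega\subset\C^n$ be any bounded convex domain with $C^\infty$ boundary.
\begin{enumerate}[(a)]
\item Let $(\mathcal K,\kappa)$ be $(K,0)$ or $(S,1)$. Let $X=X_1\cdots X_m$, $m\ge0$, where $X_i$ is differentiation along $v_i\in\C^n$ in either $z$ or $w$. For all $\eps,M>0$ and all $z,w\in\Ob$, not both on $\partial\Omega$,
\begin{equation}\label{eq:main}
|X\mathcal K(z,w)|\le C\sum_h\frac{h^{\kappa-\eps}\prod_i\|v_i\|_{z,h}}{|B(z,h)|}\Big(1+\frac{|\rho(z)|}{h}+\|w-z\|_{z,h}\Big)^{-M},
\end{equation}
where $C$ depends only on $\rho$, $m$, $\eps$ and $M$.
\item Let $1\le p\le\infty$ and $0\le\sigma<s$. Then $\Sz$ is bounded from $W^{s,p}(\partial\Omega)$ to $W^{\sigma,p}(\partial\Omega)$. In every degree, $P_q$, $T_q$, $T_q^*$ and $N_q$ are bounded from $W^{s,p}(\Omega)$ to $W^{\sigma,p}(\Omega)$.
\item If one of $P_q,T_q,T_q^*,N_q$ is bounded from $L^2$ to $W^{\gamma,2}$, $\gamma\ge0$, then it is bounded from $W^{s,p}$ to $W^{\sigma,p}$ whenever $1\le p\le\infty$, $s\ge0$ and $0\le\sigma<s+\gamma$.
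\end{enumerate}
\end{mthm}

For $p<2$ the operators are understood as extensions from $L^2\cap W^{s,p}$.

\begin{corollary}\label{cor:main}
Let $\Omega$ be as above.
\begin{enumerate}[(i)]
\item With $\delta=|\rho(z)|+\big|\sum_j\frac{\partial\rho}{\partial z_j}(z)(w_j-z_j)\big|$,
$$|S(z,w)|\le\frac{C_\eps\,\delta^{1-\eps}}{|B(z,\delta)|},\qquad |K(z,w)|\le\frac{C_\eps\,\delta^{-\eps}}{|B(z,\delta)|}.$$
\item The Bergman projection $P_0$ maps $L^p$ to $L^{\tilde p}$ for $1\le\tilde p<p\le\infty$.
\item Let $z\ne w$ be boundary points. If the complex line through them has finite order of contact with $\partial\Omega$ at $z$, then $S$ and $K$ are smooth up to the boundary near $(z,w)$.
\end{enumerate}
\end{corollary}

\begin{remark}
One cannot take $\sigma=s$ in (b). The Appendix gives, for each $n\ge2$, a smooth convex domain on which neither $\Sz$ nor $P_0$ preserves any H\"older class. Our method does not recover the loss-free estimates known in finite type, and it uses the boundedness of $\Omega$.
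\end{remark}

Sharp estimates for the two projections go back to Phong and Stein \cite{PhSt77} for strictly pseudoconvex domains, and to Nagel, Rosay, Stein and Wainger \cite{NRSW89} for finite type in $\C^2$. The work closest to ours is that of McNeal \cite{Mc94} and McNeal and Stein \cite{McSt94,McSt97}. On convex domains of finite type they bound $K$, $S$ and their derivatives, and prove $L^p$ Sobolev and Lipschitz estimates for $P_0$ and $\Sz$, all without loss. Charpentier and Dupain \cite{ChDu14} treat a wider class of finite type domains. Benguria \cite{Be16} brought John ellipsoids into the subject. For tubes over a class of convex polynomials she bounds $S$ by the quantity that corresponds there to $h/|B(z,h)|$, and she raises the question of weaker hypotheses. Her paper was our starting point.

The earlier results we know in infinite type concern special domains. Halfpap, Nagel and Wainger \cite{HNW10} study tubes in $\C^2$ and find that the kernels can be singular off the boundary diagonal. For this reason we state \eqref{eq:main} as a sum over scales and not in terms of McNeal's pseudodistance. Ha \cite{Ha17} proves Lipschitz-type bounds for $P_0$ on a class of convex domains of infinite type in $\C^2$. For arbitrary smooth convex domains, Boas and Straube \cite{BS91a,BS91b} proved the $L^2$ Sobolev estimates. Part (b) extends their theorem, up to $\eps$, to all $p$.

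For the $\db$-Neumann and Kohn Laplacians, the classical H\"older estimates assume strict pseudoconvexity \cite{GrSt77}, finite type in $\C^2$ \cite{FeKo88,Ch88,CNS92}, or finite type together with a Levi form that is diagonalizable \cite{FKM90} or has comparable eigenvalues \cite{Ko02}. Parts (b) and (c) assume nothing beyond smoothness and convexity.

\subsection{Methods}

We apply each operator to a test function of frequency $1/h$ centered at $z$. We then show that the result is $\Oh$ outside a set that is only slightly larger than an ellipsoid. After that, the Cauchy--Schwarz inequality turns $L^2$ bounds into $L^1$ bounds. The passage from $L^2$ to H\"older estimates one frequency at a time is due to Fefferman and Kohn \cite{FeKo88}; see also \cite{FKM90}.

In Section \ref{prelim} we observe that, by the theorem of Boas and Straube, the operators almost preserve frequency. This takes the place of subellipticity. Section \ref{geometry} supplies the substitute for the doubling property, which fails in infinite type. A smooth function that varies by at most $t$ on a convex body has derivatives $O(t^{1-\eps})$ in the coordinates of the John ellipsoid. Together with convexity, this shows that balls of the path metric defined by $\|\cdot\|_{w,h}$ grow only polynomially, up to a factor $h^{-\eps}$.

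In Section \ref{decay} we deduce decay outside a small enlargement of $z+B(z,h)$. The weighted estimate used there follows Donnelly and Fefferman \cite{DoFe83} and Berndtsson and Charpentier \cite{BeCh00}. The use of such estimates for kernel decay appears in \cite{Ch91,De98}. This is enough for $K$ and $S$. The operators on forms have further singularities at intermediate scales, and Section \ref{long} controls them by a Caccioppoli inequality along the long axes of the John ellipsoid. The Main Theorem is proved in Section \ref{proof}.

\section{Preliminaries}\label{prelim}

\subsection{The operators}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and $(\cdot,\cdot)$ for the pointwise inner product of forms. We drop the degree $q$. On smooth forms of the appropriate degrees (see \cite[Chapter 2]{St10}),
\begin{equation}\label{eq:hodge}
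T^*=N\db=\db N,\qquad \db T=P,\qquad \db^*T^*=I-P,\qquad N=T^*T+TT^*.
\end{equation}
The operator $\Box=\db\db^*+\db^*\db$ acts on coefficients as a constant multiple of the Laplacian $\Delta$.

Let $\Sigma f(w)=\int_\Omega S(w,\zeta)f(\zeta)\,dV(\zeta)$. Then $\Sigma=\mathcal P\Sz\mathcal P^*$, where $\mathcal P$ is the Poisson integral. So $\Sigma$ is self-adjoint on $L^2(\Omega)$, and
\begin{equation}\label{eq:sigma}
\int_{\partial\Omega}g\,\overline{\Sigma f}=\langle g,f\rangle\qquad\text{for holomorphic }g\in C^\infty(\Ob).
\end{equation}

We use the following result of \cite{BS91a,BS91b}.

\begin{BS}
If a smoothly bounded domain in $\C^n$ has a defining function that is plurisubharmonic on the boundary, then $N_q$ $(1\le q\le n)$ and $\Sz$ are bounded on $W^{k,2}$ for every $k\ge0$.
\end{BS}

By Sobolev embedding, \eqref{eq:hodge}, and elliptic regularity for $\mathcal P$ and $\mathcal P^*$, there is a $k_0$ such that
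\begin{equation}\label{eq:BS}
\|Af\|_{C^k}\le C_k\|f\|_{C^{k+k_0}}\qquad(k\ge0)
\end{equation}
for $A=P,T,T^*,N,\Sigma,\Sz$. In particular $K$ and $S$ are smooth on $\Ob\times\Omega$ and on $\Omega\times\Ob$.

\subsection{Families}

Fix $0<\eta<1/20$, and for $0<h\le\frac12$ put
$$H=h^{1-\eta},\qquad L=\log(1/h).$$
Our functions and forms come in families, which depend on $h$ and possibly on other parameters such as a point $z$. Constants are independent of all these parameters, but may depend on $\eta$. The exception is that in an exponent $C\eta$, the constant $C$ does not depend on $\eta$. An inequality containing $\eps$ is asserted for every $\eps>0$. We write $\Oh$ for a quantity that is $O(h^k)$ for every $k$. We assume that $h$ is small whenever convenient. For $h$ bounded below, the estimates we need will be immediate from \eqref{eq:BS}.

\begin{definition}
A family $f$ of smooth forms on $\Ob$ is \emph{$h$-smooth} if there is an $M_0$ such that $\|f\|_{C^k}\le C_kh^{-k-M_0}$ for all $k$. It is \emph{$H$-smooth} if the same holds with $H$ in place of $h$. It is \emph{oscillating} if $\langle f,g\rangle=\Oh$ for every $H$-smooth family $g$, which may depend on additional parameters. It is \emph{negligible} on a set if it and all its derivatives are uniformly $\Oh$ there.
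\end{definition}

By \eqref{eq:BS} and duality, the operators $P,T,T^*,N,\Sigma$ preserve each of the first three properties. So does multiplication by an $H$-smooth function.

We recall three standard facts, for $0<\delta\le1$ and integers $l>\max(\sigma,k)$. The first two are
\begin{align}
\|f\|_{W^{\sigma,p}}&\le C\big(\delta^{-\sigma}\|f\|_{L^p}+\delta^{l-\sigma}\|f\|_{C^l}\big),\label{eq:int1}\\
|\nabla^kf(w)|&\le C\big(\delta^{-k-n}\|f\|_{L^2(\Omega\cap\BB(w,\delta))}+\delta^{l-k}\|f\|_{C^l}\big),\label{eq:int2}
\end{align}
where $\BB$ denotes a Euclidean ball. The third is that extension and mollification give approximations $f_\delta$ with
\begin{equation}\label{eq:approx}
\|f-f_\delta\|_{L^p}\le C\delta^s\|f\|_{W^{s,p}},\qquad\|f_\delta\|_{C^k}\le C_k\delta^{-k-2n}\|f\|_{L^p}.
\end{equation}
Take $\delta$ in \eqref{eq:int1} to be a power of $h$ with exponent slightly greater than $1$, and take $l$ large. This gives
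\begin{equation}\label{eq:bern}
\|f\|_{W^{\sigma,p}}\le h^{-\sigma-\eps}\|f\|_{L^p}+\Oh\qquad\text{for $h$-smooth }f.
\end{equation}
Here and below, constants are absorbed into $h^{-\eps}$. Both \eqref{eq:approx} and \eqref{eq:bern} also hold on $\partial\Omega$.

\subsection{Test functions}

We use a one-sided Littlewood--Paley decomposition in the manner of Rychkov \cite{Ry99}. Let $\psi$ be continuous and rapidly decreasing on $[1,\infty)$, with $\int\psi=1$ and $\int x^k\psi(x)\,dx=0$ for all $k\ge1$ \cite[Chapter VI, \S3.2]{St70}. Let $\vartheta\in C_c^\infty(\frac12\Omega)$ be real with integral $1$. For $z\in\Ob$ and $0<h\le1$ put
$$\phi_{z,h}(w)=\int_1^{h^{-\eta/2}}\psi(x)\,(xh)^{-2n}\,\vartheta\Big(z+\frac{w-z}{xh}\Big)\,dx,\qquad a_{z,h}=\phi_{z,h}-\phi_{z,2h}\quad(h\le\tfrac12).$$
Note that $\phi_{z,1}=0$. The supports of both functions consist of points
\begin{equation}\label{eq:supp}
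(1-s)z+sy,\qquad y\in\tfrac12\Omega,\quad h\le s\le\min(1,2h^{1-\eta/2}),
\end{equation}
and $\rho\le-s/2$ at such a point. Their derivatives of order $k$ in $(z,w)$ are bounded by
\begin{equation}\label{eq:size}
C_{k,l}\,h^{-2n-k}(1+|w-z|/h)^{-l}\qquad\text{for every }l.
\end{equation}
Taylor's formula and the moment conditions give, for every $k$,
\begin{equation}\label{eq:moment}
\Big|\int G\,\phi_{z,h}-G(z)\Big|+\Big|\int G\,a_{z,h}\Big|\le C_kh^k\|G\|_{C^k}.
\end{equation}
Thus $a_{z,h}$ and its derivatives are $h$-smooth and oscillating.

\begin{claim}\label{cl:interior}
If $\rho(z)<-H$, there is an $a'\in C_c^\infty(\Omega\cap\BB(z,H))$ such that $a_{z,h}-\Box a'$ is negligible on $\Ob$.
\end{claim}

\begin{proof}
Choose $0<c<1$ so that $\BB(z,cH)\subset\Omega$. The convolution of $a_{z,h}$ with the fundamental solution of $\Box$ is negligible outside $\BB(z,cH/2)$, by \eqref{eq:supp} and \eqref{eq:moment}. Multiply it by an $H$-smooth cutoff supported in $\BB(z,cH)$ and equal to $1$ on $\BB(z,cH/2)$.
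\end{proof}

\section{Derivatives of convex functions on thin sets}\label{geometry}

By convexity, $|\rho(z+\zeta v)-\rho(z)|\le|\zeta|h$ for $v\in B(z,h)$ and $|\zeta|\le1$. For $z$ in a bounded set and $h\le t\le 1$ we have
\begin{equation}\label{eq:norms}
\begin{gathered}
c|v|\le\|v\|_{z,h}\le C|v|/h,\qquad|D\rho(z)v|\le h\|v\|_{z,h},\\
\|v\|_{z,t}\le\|v\|_{z,h}\le(t/h)\|v\|_{z,t}.
\end{gathered}
\end{equation}
Here $D$ is the real derivative. Let $\mathfrak E(z,h)$ be the John ellipsoid of $B(z,h)$ \cite{Jo48}, so that $\mathfrak E\subset B\subset\sqrt{2n}\,\mathfrak E$. By uniqueness it is invariant under $v\mapsto e^{i\theta}v$. Hence it has the form $\{\sum|v_i|^2/\tau_i^2\le1\}$ in suitable unitary coordinates.

\begin{lemma}\label{lem:flat}
Let $E$ be a convex body contained in a fixed ball, and suppose that $\rho$ varies by at most $t$ on $E$. Then for $k\ge1$,
$$|D^k\rho(w)(v_1,\ldots,v_k)|\le C_{k,\eps}\,t^{1-\eps},\qquad w\in E,\quad v_i\in E-E.$$
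\end{lemma}

\begin{proof}
We may assume $t\le1$. By John's theorem there is an affine map $\Phi$ such that $\tilde E=\Phi^{-1}E$ lies between $\BB(0,1)$ and $\overline{\BB}(0,2n)$. Its linear part is bounded. So $\tilde\rho=\rho\circ\Phi-\rho(w)$ has bounded derivatives of every order, and $|\tilde\rho|\le t$ on $\tilde E$.

Let $x=\Phi^{-1}w$ and $s=t^{1/l}$, where $l>k$. For $y\in\BB(0,1)-x$ the point $x+sy$ lies in $\tilde E$. Hence the Taylor polynomial of degree $l-1$ of $y\mapsto\tilde\rho(x+sy)$ is $O(t)$ on this ball, and so its coefficients are $O(t)$. That is, $|D^k\tilde\rho(x)|\le Ct^{1-k/l}$. Take $l$ large.
\end{proof}

We apply this to $w+B(w,t)$ and to the convex bodies
$$\Gamma(z,t)=\{w\,:\,\rho(w)\le\rho(z)+t,\ \ D\rho(z)(w-z)\ge-t\}\supset z+B(z,t),$$
on which $|\rho-\rho(z)|\le t$.

\begin{claim}\label{cl:compare}
If $z\in\Ob$, $t\le1$ and $w,w'\in\Gamma(z,t)$, then $\|v\|_{w',t}\le C_\eps t^{-\eps}\|v\|_{w,t}$.
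\end{claim}

\begin{proof}
Let $v\in B(w,t)$. Then $D\rho(z)(w\pm v-z)\le\rho(w\pm v)-\rho(z)\le2t$. The two left sides add up to at least $-2t$, so each is at least $-4t$. Thus $w+B(w,t)\subset\Gamma(z,4t)$. Lemma \ref{lem:flat} and Taylor's formula give, for $|\zeta|\le1$,
$$\rho(w'+\zeta v)-\rho(w')\le C|\zeta|t^{1-\eps}+C|\zeta|^l.$$
For $l\ge1/\eps$ and $|\zeta|\le ct^\eps$ this is at most $t$.
\end{proof}

From here to the end of Section \ref{long}, one of the parameters is a point
$$z\in\Ob\quad\text{with}\quad\rho(z)\ge-H,$$
and we set $t=h^{1-4\eta}$.

Suppose that $s=\|w'-w\|_{w,H}\le\frac14$ and $v\in B(w,H)$. Then $\rho(w'+(1-2s)v)\le\rho(w)+(1-s)H\le\rho(w')+H$, so $(1-2s)B(w,H)\subset B(w',H)$. The norms $\|\cdot\|_{w,H}$ are therefore continuous and slowly varying in $w\in\C^n$. Let $d_0(w)$ be the distance from $z$ to $w$ in the associated path metric. By \cite[Theorem 1.4.10]{Ho83} there is a partition of unity $\{\chi_\nu\}$ of bounded overlap, with $\chi_\nu$ supported in $w_\nu+\frac14B(w_\nu,H)$ and with derivatives bounded in these norms. The smooth function $d=\sum d_0(w_\nu)\chi_\nu$ then satisfies
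\begin{equation}\label{eq:d}
|d-d_0|\le1,\qquad|D^kd(w)(v_1,\ldots,v_k)|\le C_k\prod\|v_i\|_{w,H}\quad(k\ge1).
\end{equation}
For $j=1,2,\ldots$ define
$$U_j=\{w\in\Ob\,:\,\rho(w)\ge-jH,\ \ d(w)\le jh^{-\eta}\}.$$

\begin{lemma}\label{lem:chain}
For fixed $j$ and small $h$, we have $U_j\subset\Gamma(z,t)$ and $U_j\subset z+h^{-6\eta}B(z,h)$. Moreover, $h^{6\eta}B(z,h)\subset B(w,\delta)$ whenever $w\in U_j$ and $\delta\ge\frac12h^{1+\eta}$.
\end{lemma}

\begin{proof}
Each point of $U_j$ is joined to $z$ by a path $w(x)$ of length at most $R=2jh^{-\eta}$. Suppose the path meets $\partial\Gamma(z,t)$, and let $w_0$ be the first point at which it does. By \eqref{eq:norms}, $|\rho(w_0)-\rho(z)|\le RH<t$. Put $e=w_0-z$. Since $D^2\rho\ge0$, Lemma \ref{lem:flat} gives, along the path up to $w_0$,
$$|D^2\rho(w)(\dot w,e)|\le D^2\rho(w)(\dot w,\dot w)^{1/2}D^2\rho(w)(e,e)^{1/2}\le C(Ht)^{(1-\eps)/2}\|\dot w\|_{w,H}.$$
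Integrate this, and use $D\rho(w_0)e\ge\rho(w_0)-\rho(z)$. We get
$$D\rho(z)e\ge-RH-CR(Ht)^{(1-\eps)/2}\ge-Ch^{1-7\eta/2-\eps}>-t$$
if $\eps<\eta/2$. So $w_0$ is an interior point of $\Gamma(z,t)$, a contradiction.

Thus the path stays in $\Gamma(z,t)$. By Claim \ref{cl:compare} its endpoint $w$ satisfies $\|w-z\|_{z,h}\le(t/h)\,Ct^{-\eps}R\le h^{-6\eta}$. In the same way, for $\delta=\frac12h^{1+\eta}$, we have $\|v\|_{w,\delta}\le(t/\delta)\,Ct^{-\eps}\|v\|_{z,t}\le h^{-6\eta}\|v\|_{z,h}$.
\end{proof}

For a real function $\varphi$ write $\partial\varphi[v]=\sum\varphi_jv_j$ and $\varphi''[v]=\sum\varphi_{j\bar k}v_j\bar v_k$.

\begin{claim}\label{cl:psh}
There is a $\lambda\in C^\infty(\Ob)$ with $0\le\lambda\le1$ and $\|\lambda\|_{C^2}\le h^{-C}$ such that, at points $w$ with $\rho(w)\ge-jH$,
$$\lambda''[v]\ge64\,|\partial\lambda[v]|^2+c_jL^{-1}\|v\|_{w,H}^2.$$
\end{claim}

\begin{proof}
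Let $K'$ be the Bergman kernel of $\Omega'=\{\rho<H\}$ and let $\Psi(w)=\log K'(w,w)$. On $\Ob$ we have $|\Psi|\le C_1L$ and $\|\Psi\|_{C^2}\le h^{-C}$, by the Cauchy estimates. Recall that $K'(w,w)\Psi''[v]$ is the supremum of $|\partial g(w)[v]|^2$ over holomorphic $g$ of norm at most one in $L^2(\Omega')$ with $g(w)=0$.

If $\|v\|_{w,H-\rho(w)}=1$, then $w+\zeta v\in\partial\Omega'$ for some $|\zeta|=1$. A supporting hyperplane at that point gives a complex affine function $F$ with $\operatorname{Re}F<1$ on $\Omega'$, $F(w)=0$ and $|\partial F[v]|\ge1$. Testing with $g=\frac F{2-F}K'(\cdot,w)K'(w,w)^{-1/2}$ shows that $\Psi''[v]\ge\frac14$. By \eqref{eq:norms}, $\Psi''[v]\ge c_j\|v\|^2_{w,H}$ for all $v$. Now take $\lambda=\frac1{200}\exp(\Psi/(C_1L))$.
\end{proof}

\section{Decay away from the John ellipsoid}\label{decay}

\begin{definition}
A family $f$ is \emph{localized} if $\|f\|_{L^2(\Omega\setminus U_j)}=\Oh$ for some fixed $j$. It is a \emph{packet} if it is $h$-smooth, oscillating and localized.
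\end{definition}

By \eqref{eq:int2} with $\delta=h^2$, a packet is negligible outside $U_{j+1}$. The purpose of this section is to prove the following.

\begin{proposition}\label{prop:packet}
The operators $P,T,T^*,N$ and $\Sigma$ map packets to packets.
\end{proposition}

\subsection{A weighted estimate}

Fix a smooth $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For fixed $j$ and $M\in\R$ put
$$\Lambda=\exp\big(ML\,\chi_0(h^\eta d-j)\big).$$
Then $\Lambda=1$ on $U_j$, and $\Lambda=h^{-M}$ where $d\ge(j+1)h^{-\eta}$. By \eqref{eq:d},
\begin{equation}\label{eq:weight}
|D^k(\log\Lambda)(w)(v_1,\ldots,v_k)|\le C_kLh^\eta\prod\|v_i\|_{w,H}\qquad(k\ge1).
\end{equation}
In particular $\Lambda$ is $H$-smooth. Changing the sign of $M$ replaces $\Lambda$ by $1/\Lambda$.

If $v$ is a $(0,q)$-form and $J$ is an increasing multi-index of length $q-1$, let $v^J=(v_{1J},\ldots,v_{nJ})\in\C^n$. Put $|v|_*^2=\sum_J\|v^J\|_{w,H}^2$. Then $|v|_*\ge c|v|$.

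\begin{lemma}\label{lem:agmon}
Let $\beta$ be an $h$-smooth $\db$-closed $(0,q)$-form, $q\ge1$, which is uniformly $\Oh$ where $\rho<-jH$. Suppose that $v=N\beta$ is oscillating, and let $u=\db^*v$. Then $u$ and $v$ are negligible where $\rho\le-(j+2)H$, and
$$\int_\Omega\big(|u|^2+L^{-1}|v|_*^2\big)\Lambda\le C\int_\Omega|(\beta,v)|\,\Lambda+\Oh.$$
\end{lemma}

\begin{proof}
We have $\db v=0$ and $\db u=\Box v=\beta$. If $\rho(w)\le-(j+1)H$, then $\Delta v=\Oh$ on $\BB(w,cH)$. So $v(w)$ differs by $\Oh$ from the average of $v$ against a radial bump supported in that ball. The average is $\Oh$ because $v$ is oscillating. With \eqref{eq:int2}, this proves the first assertion. It also shows that integrals containing a factor $v$ may be restricted to $V=\{w\in\Omega:\rho(w)\ge-(j+1)H\}$, at a cost $\Oh$.

Let $\varphi=\lambda-\log\Lambda$, and let $\|\cdot\|_\varphi$ be the norm of $L^2(\Omega,e^{-\varphi})$. By Claim \ref{cl:psh} and \eqref{eq:weight}, for small $h$,
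$$\varphi''[\xi]\ge25\,|\partial\varphi[\xi]|^2+cL^{-1}\|\xi\|^2_{w,H}\qquad(w\in V,\ \xi\in\C^n).$$
Put $I^2=\int_V\sum_J\varphi''[v^J]e^{-\varphi}$ and $v'=\sum_J\partial\varphi[v^J]\,d\bar w_J$. Then $\|v'\|_\varphi\le I/5+\Oh$. The weighted adjoint of $\db$ sends $v$ to $u+v'$. Since $\Omega$ is pseudoconvex, the Kohn--Morrey--H\"ormander inequality \cite[Proposition 2.4]{St10} gives $I\le\|u+v'\|_\varphi+\Oh$. Hence
$$I\le\tfrac54\|u\|_\varphi+\Oh,\qquad\|v'\|_\varphi\le\tfrac14\|u\|_\varphi+\Oh.$$
Finally,
$$\|u\|_\varphi^2=\langle\db(e^{-\varphi}u),v\rangle\le\int_\Omega|(\beta,v)|e^{-\varphi}+\|u\|_\varphi\|v'\|_\varphi.$$
We absorb the last term and note that $e^{-\varphi}\approx\Lambda$.
\end{proof}

\subsection{The operators on forms}

Let $f$ be a packet, negligible outside $U_j$. We only have to show that its images are localized. Apply Lemma \ref{lem:agmon} with $M>0$ and $\beta=\db f$. Then $v=T^*f$ is oscillating, and $u=f-Pf$. By the Cauchy--Schwarz inequality,
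$$\int_\Omega(|u|^2+|v|^2)\Lambda\le CL^2\int_\Omega|\beta|^2\Lambda+\Oh\le C_Mh^{-M_1},$$
where $M_1$ does not depend on $M$. Since $M$ is arbitrary, $u$ and $v$ are $\Oh$ in $L^2(\Omega\setminus U_{j+2})$. So $T^*f$ and $Pf$ are packets. In top degree this is trivial, because $T^*=0$ and $P=I$.

If $f$ has positive degree, the same argument applies to $\beta=Pf$, for which $u=Tf$. So $Tf$ is a packet. By \eqref{eq:hodge}, so is $Nf$.

\subsection{The Szeg\H{o} operator}

Let $f$ be a packet of degree $0$, negligible outside $U_j$, and let $F=\Sigma f$. Since $F$ is holomorphic and oscillating, the mean value property gives $F=\Oh$ where $\rho\le-H$. Take $M>0$ and put $\mathcal J=\int_{\partial\Omega}|F|^2\Lambda$.

The function $G=\Lambda\,(1-e^{\rho/H})$ is nonnegative on $\Omega$ and vanishes on $\partial\Omega$. By \eqref{eq:weight}, $\Delta G\le-c\Lambda/H^2$ where $\rho\ge-H$. Green's identity gives
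$$0\le\int_\Omega G\,\Delta|F|^2=\int_\Omega|F|^2\Delta G+\frac1H\int_{\partial\Omega}|F|^2\Lambda|\nabla\rho|.$$
Therefore
\begin{equation}\label{eq:layer}
\int_\Omega|F|^2\Lambda\le CH\mathcal J+\Oh.
\end{equation}

The form $\beta=F\db\Lambda$ is closed, $h$-smooth and oscillating, and $|(\beta,v)|\le CLh^\eta\Lambda|F||v|_*$. Apply Lemma \ref{lem:agmon} with the weight $1/\Lambda$. For $u=T\beta$ we get
$$\int_\Omega|u|^2/\Lambda\le CL^3h^{2\eta}\int_\Omega|F|^2\Lambda+\Oh\le CL^3h^{1+\eta}\mathcal J+\Oh.$$
The function $|u|^2/\Lambda$ is $h$-smooth. By the trace theorem for $W^{1,1}$ and \eqref{eq:bern},
$$\int_{\partial\Omega}|u|^2/\Lambda\le h^{-1-\eta/2}\int_\Omega|u|^2/\Lambda+\Oh\le\tfrac1{16}\mathcal J+\Oh.$$
Now $g=\Lambda F-u$ is holomorphic. By \eqref{eq:sigma} and the last three displays,
$$\mathcal J=\int_{\partial\Omega}u\bar F+\langle g,f\rangle\le\tfrac12\mathcal J+C(\mathcal J^{1/2}+1)\,\|\Lambda^{1/2}f\|+\Oh.$$
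Hence $\mathcal J\le C_Mh^{-M_1}$ with $M_1$ independent of $M$. By \eqref{eq:layer}, $F$ is localized. Proposition \ref{prop:packet} is proved. \qed

\section{Decay along the long axes}\label{long}

In this section there is one more parameter, a vector $\nu$ with
$$\nu\in h^{4\eta}B(z,h),\qquad r=|\nu|\ge H.$$
Let $Y=\sum\bar\nu_i\,\partial/\partial\bar w_i$ and $\bar Y=\sum\nu_i\,\partial/\partial w_i$.

\begin{proposition}\label{prop:long}
Let $b$ be a packet. Suppose that for every $k$ we can write $b=(h^{2\eta}\bar Y)^kb_k$, where $b_k$ is $h$-smooth, is negligible outside $\BB(z,r)$, and satisfies $\|b_k\|\le C_kh^{-n}$. Then for $A=P,T,T^*,N$,
$$\|Ab\|_{L^2(\Omega\setminus\BB(z,3r))}=\Oh.$$
\end{proposition}

The field $Y$ commutes with $\db$, but it is not tangent to $\partial\Omega$. We first show that the resulting boundary terms are of lower order.

\begin{claim}\label{cl:parts}
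If $f$ and $g$ are $h$-smooth and $f$ is localized, then
$$\big|\langle f,(-\bar Y)^kg\rangle-\langle Y^kf,g\rangle\big|\le h^{-\eps}\sum_{i<k}\int_\Omega|Y^if||g|+\Oh.$$
\end{claim}

\begin{proof}
By Leibniz's rule, $(f,(-\bar Y)^kg)=\sum_{i=0}^k(-1)^i\binom kiY^i(Y^{k-i}f,g)$. So it suffices to prove
\begin{equation}\label{eq:bdry}
\Big|\int_\Omega Y^iF\Big|\le h^{-\eps}\int_\Omega|F|+\Oh
\end{equation}
for an $h$-smooth localized function $F$.

Given $l$, choose a smooth $\Theta$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, such that $1-\Theta$ is orthogonal on $[-2,0]$ to the polynomials of degree less than $l$. Let $s=h^{1+\eps}$. The coarea formula and Taylor's formula in the variable $\rho$ give
$$\Big|\int_\Omega(Y^iF)\,(1-\Theta(\rho/s))\Big|\le Cs^l\|F\|_{C^{l+i}}\le Ch^{\eps l-i-M_0}.$$
In $\int(Y^iF)\,\Theta(\rho/s)$ we can integrate by parts without boundary terms. Since $\nu\in(h/t)B(z,t)$, Lemma \ref{lem:flat} gives $|Y^m\rho|\le C(h/t)^mt^{1-\eps}\le Ch^{1-\eps}$ on $\Gamma(z,t)$ for $m\ge1$. Thus $|Y^i\Theta(\rho/s)|\le Ch^{-2i\eps}$ on $\Gamma(z,t)$. Outside $\Gamma(z,t)$ the function $F$ is negligible, by Lemma \ref{lem:chain}. Since $l$ and $\eps$ are arbitrary, \eqref{eq:bdry} follows.
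\end{proof}

Call a packet $f$ \emph{regular} if there is an $M_0$, independent of $k$, such that
$$\|Y^kf\|_{L^2(\Omega\cap\BB(z,\theta r))}\le C_{k,\theta}\,h^{-M_0}\qquad\text{for all }k\ge0,\ \theta<2.$$

\begin{claim}\label{cl:cacc}
Let $f$ be a packet, and let $\alpha,\beta$ be regular packets. Suppose that $\db f=\beta$, and that $\langle f,\db\xi\rangle=\langle\alpha,\xi\rangle$ for all forms $\xi$ that are smooth on $\Ob$ and supported in $\BB(z,2r)$. Then $f$ is regular.
\end{claim}

\begin{proof}
Take an $M_0$ that works for $\alpha$ and $\beta$ and satisfies $\|f\|\le Ch^{-M_0}$. We prove the bound $C_{k,\theta,\eps}h^{-M_0-\eps}$, for all $\eps$ and $\theta$, by induction on $k$. Let $k\ge1$. Let $0\le\chi\le1$ equal $1$ on $\BB(z,\theta r)$ and be supported in $\BB(z,\theta'r)$, where $\theta<\theta'<2$, with $|\nabla^i\chi|\le C_ir^{-i}$. Let $\mathcal M$ be $1$ plus the sum of the $L^2(\Omega\cap\supp\chi)$ norms of $Y^if$ for $i<k$, and of $Y^i\alpha$ and $Y^i\beta$ for $i\le k$. It suffices to show that $x=\|\chi Y^kf\|$ is at most $Ch^{-\eps}\mathcal M$.

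Let $\iota$ be contraction with $Y$. Then $\db\iota+\iota\db=Y$, and $\iota$ has norm at most $r$. For $\xi=\chi^2\iota Y^{k-1}f$ we find
$$\db\xi=\chi(\chi Y^kf+\mathcal R),\qquad\mathcal R=2\db\chi\wedge\iota Y^{k-1}f-\chi\,\iota Y^{k-1}\beta,$$
and $\|\xi\|+\|\mathcal R\|\le C\mathcal M$. If $f$ has degree $0$, then $\xi=0$ and we are done. In general $x^2\le|\langle Y^kf,\db\xi\rangle|+C\mathcal Mx$. By hypothesis, $\langle f,\bar Y^k\db\xi\rangle=\langle\alpha,\bar Y^k\xi\rangle$. Applying Claim \ref{cl:parts} to both sides of this identity gives
$$|\langle Y^kf,\db\xi\rangle|\le Ch^{-\eps}\mathcal M\big(\|\db\xi\|+\|\xi\|\big)+\Oh.$$
Hence $x^2\le Ch^{-\eps}\mathcal M(x+\mathcal M)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Let $\chi$ be a real $H$-smooth function equal to $0$ on $\BB(z,2r)$ and to $1$ outside $\BB(z,3r)$. By Proposition \ref{prop:packet}, $g=\chi^2Ab$ is a packet, and so are its images under our operators. It is regular because it vanishes on $\BB(z,2r)$. Apply Claim \ref{cl:cacc} successively with
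$$(f,\alpha,\beta)=(Pg,0,0),\quad(Tg,0,Pg),\quad(T^*g,\,g-Pg,\,0),\quad(Ng,Tg,T^*g),$$
omitting the second and fourth triples if $g$ has degree $0$. We conclude that $A^*g$ is regular. By Claim \ref{cl:parts},
$$\|\chi Ab\|^2=\langle A^*g,b\rangle=h^{2\eta k}\langle A^*g,\bar Y^kb_k\rangle\le C_kh^{2\eta k-M_0-n-1}$$
for every $k$, with $M_0$ independent of $k$.
\end{proof}

\section{Bounds for the kernels and the operators}\label{proof}

We now prove the Main Theorem. We treat the kernels first, then the Szeg\H{o} projection, and then the operators on forms.

\subsection{The pointwise bound}

We may assume that $|v_i|=1$. By Hermitian symmetry it suffices to estimate $X\mathcal K(w,z)$. Write $X=X'X''$, where $X'$ acts on $z$ and $X''$ acts on $w$.

Let $\zeta\in\Omega$ and $\delta=|\rho(\zeta)|$. On the ellipsoid $\zeta+\frac12\mathfrak E(\zeta,\delta)$ we have $-2\delta<\rho<0$. A function $g$ in the Hardy space satisfies $\int_{-2\delta<\rho<0}|g|^2\le C\delta\int_{\partial\Omega}|g|^2$. So, by the Cauchy estimates on the ellipsoid, the functional $g\mapsto X'g(\zeta)$ on the Bergman or Hardy space has norm at most
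\begin{equation}\label{eq:eval}
C\,\delta^{\kappa/2}\,|B(\zeta,\delta)|^{-1/2}\prod\|v_i\|_{\zeta,\delta},
\end{equation}
where the product is over the factors of $X'$. The same holds for $X''$. The number $|X\mathcal K(\zeta',\zeta)|$ is at most the product of the norms of these two functionals, at $\zeta$ and $\zeta'$ respectively.

Let $A=P_0$ or $\Sigma$, according as $\mathcal K=K$ or $S$. By \eqref{eq:moment}, $X\mathcal K(w,z)=\sum_hF_h(w)$, where
$$F_h(w)=\int X\mathcal K(w,\zeta)\,a_{z,h}(\zeta)\,dV(\zeta)=\pm X''A(X'a_{z,h})(w).$$
If $\rho(z)<-H$, then $F_h=\Oh$. This follows from Claim \ref{cl:interior} and \eqref{eq:BS}, because $\mathcal K$ is harmonic in $\zeta$.

If $\rho(z)\ge-H$, then $X'a_{z,h}$ is a packet. By Proposition \ref{prop:packet}, $F_h$ is negligible outside some $U_j$. Let $w\in U_j$ and $h'=h^{1+\eta}$. Since $F_h$ is $h$-smooth, \eqref{eq:moment} gives
$$F_h(w)=\iint X\mathcal K(\zeta',\zeta)\,\phi_{w,h'}(\zeta')\,a_{z,h}(\zeta)\,dV(\zeta')\,dV(\zeta)+\Oh.$$
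Both supports lie in $U_{j+1}\cap\{\rho\le-h'/2\}$. So Lemma \ref{lem:chain} and \eqref{eq:eval} give
$$|F_h(w)|\le Ch^{\kappa-(12n+6m+1)\eta}\,|B(z,h)|^{-1}\prod\|v_i\|_{z,h}.$$
In this last case the bracket in \eqref{eq:main} is at most $3h^{-6\eta}$. In the cases where $F_h(w)=\Oh$, we use that the bracket is at most $C/h$, that $|B(z,h)|\le C$, and that $\|v_i\|_{z,h}\ge c$. Choosing $\eta$ with $(12n+6m+6M+1)\eta\le\eps$ proves (a).

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) By \eqref{eq:norms} the bracket in \eqref{eq:main} is at least $1+\delta/h$. The sum is therefore bounded when $\delta\ge c$, and we may assume that $\delta$ is small. For $h\le\delta$ we have $|B(z,h)|\ge(h/\delta)^{2n}|B(z,\delta)|$. For $h\ge\delta$ the convex set $B(z,h)$ contains both $\BB(0,ch)$ and $\mathfrak E(z,\delta)$. The shortest semiaxis of $\mathfrak E(z,\delta)$ is at most $C\delta$, because $|\nabla\rho(z)|\ge c$. Hence $|B(z,h)|\ge c(h/\delta)^2|B(z,\delta)|$. Now sum the two geometric series.

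(ii) Integrating \eqref{eq:main} in $w$ gives
$$\int_\Omega|K(z,w)|\,dV(w)\le C\sum_hh^{-\eps}(1+|\rho(z)|/h)^{-1}\le C|\rho(z)|^{-\eps}.$$
So $|\rho|^\eps P_0$ is bounded on $L^\infty$ and on $L^2$, and hence on $L^p$ for $p\ge2$. H\"older's inequality gives (ii) for $p\ge2$, and duality gives the rest.

(iii) For some $k\ge1$ and $|\zeta|=1$, the $k$th derivative of $\rho$ at $z$ in the direction $\zeta(w-z)$ is nonzero. By Lemma \ref{lem:flat}, $\|w'-z'\|_{z',h}\ge ch^{-1/(2k)}$ for all $(z',w')$ near $(z,w)$. So \eqref{eq:main} bounds every derivative of the kernels near $(z,w)$.
\end{proof}

\subsection{The bound for the Szeg\H{o} projection}

For $0<\delta\le\frac12$ and $z\in\partial\Omega$ let $\Sz_\delta f(z)=\int_{\partial\Omega}S((1-\delta)z,w)f(w)$. The part of a convex hypersurface inside a convex body $E$ has area at most that of $\partial E$. This in turn is at most $2n|E|$ divided by the inradius of $E$. For $E=\zeta+RB(\zeta,h)$ the resulting bound is $CR^{2n-1}|B(\zeta,h)|/h$.

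By convexity and \eqref{eq:norms}, $|\rho(w)|\le|\rho(z)|+h\|w-z\|_{z,h}$ for $z,w\in\Ob$. So whichever of $(1-\delta)z$ and $w$ we use as the base point in \eqref{eq:main}, the bracket is at least $1+\delta/h$. Integrating in the other variable, we see that both Schur integrals of $\Sz_\delta$ are at most $C\sum_hh^{-\eps}(1+\delta/h)^{-1}$. Thus
$$\|\Sz_\delta f\|_{L^p}\le C_\eps\delta^{-\eps}\|f\|_{L^p},\qquad1\le p\le\infty.$$

Let $\|f\|_{W^{s,p}(\partial\Omega)}=1$. Using \eqref{eq:approx}, write $f=f_1+\sum_hg_h$ with $g_h=f_h-f_{2h}$. Then $g_h$ is $h$-smooth and $\|g_h\|_{L^p}\le Ch^s$. By \eqref{eq:BS}, the holomorphic extension of $\Sz g_h$ has gradient at most $Ch^{-M_1}$ for some $M_1\ge1$. So $|\Sz g_h-\Sz_\delta g_h|\le C\delta h^{-M_1}$. Taking $\delta=h^{M_1+s}$ gives $\|\Sz g_h\|_{L^p}\le C_\eps h^{s-\eps}$. By \eqref{eq:bern}, $\|\Sz g_h\|_{W^{\sigma,p}}\le C_\eps h^{s-\sigma-2\eps}$, which is summable for small $\eps$. This proves (b) for $\Sz$.

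\subsection{The $L^1$ bound for forms}

Let $A$ be one of $P,T,T^*,N$, and suppose that $A$ is bounded from $L^2$ to $W^{\gamma,2}$. The value $\gamma=0$ is always allowed. We identify a scalar test function with its product with a fixed form $d\bar w_J$ of the appropriate degree.

\begin{proposition}\label{prop:L1}
For $z\in\Ob$, and for $A'=A$ or $A'=A^*$, we have $\|A'a_{z,h}\|_{L^1}\le Ch^{\gamma-C\eta}$.
\end{proposition}

\begin{proof}
We first note that if $f$ is $h$-smooth and oscillating, then
\begin{equation}\label{eq:gain}
\|A'f\|\le CH^\gamma\|f\|+\Oh.
\end{equation}
Indeed, $\|Af\|^2=\langle Af,G\rangle$ with $G=Af$, and $\|A^*f\|^2=\langle f,G\rangle$ with $G=AA^*f$. In both cases the first entry is oscillating, so we may replace $G$ by $G-G_H$ at a cost $\Oh$. Then we apply \eqref{eq:approx}.

Write $a=a_{z,h}$. Suppose that $\rho(z)<-H$, and take $a'$ from Claim \ref{cl:interior}. The operators $P,T,T^*,N$ send $\Box a'$ to $\db\db^*a'$, $\db^*a'$, $\db a'$ and $a'$ respectively. So $A'a$ is negligible outside $\BB(z,H)$. By \eqref{eq:gain}, $\|A'a\|_{L^1}\le CH^{n+\gamma}h^{-n}$, which suffices.

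Now let $\rho(z)\ge-H$. We use unitary coordinates along the axes of $\mathfrak E(z,h)$, with semiaxes $\tau_1,\ldots,\tau_n$. Let $\tau_i'$ be the largest power of $2$ not exceeding $h^{6\eta}\tau_i$.

\smallskip\noindent\emph{Step 1: averages of $a$.} Consider
\begin{equation}\label{eq:conv}
f=a*\prod_{i=1}^n\mu_i^{-2}\theta_i(w_i/\mu_i),\qquad0<\mu_i\le\tau_i',
\end{equation}
where the $\theta_i$ belong to a fixed finite set of Schwartz functions on $\C$. Then $f$ is $h$-smooth, and by Young's inequality
\begin{equation}\label{eq:young}
\|f\|\le C\min\big(h^{-n},\ (\mu_1\cdots\mu_n)^{-1}\big).
\end{equation}
Restricting the second factor in \eqref{eq:conv} to $\{|w_i|\le h^{-\eta}\mu_i\text{ for all }i\}$ changes $f$ negligibly. This set lies in $h^\eta B(z,h)$. For $v\in h^\eta B(z,h)$, and $s,y$ as in \eqref{eq:supp}, convexity gives
$$\rho\big((1-s)z+sy+v\big)\le s\rho(y)+(1-s)\rho\Big(z+\frac v{1-s}\Big)\le-\frac s2+h^{1+\eta}<0.$$
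These points also lie in $z+Ch^{\eta/2}B(z,H)$. So, up to a negligible error, $f$ has compact support in $\Omega\cap U_2$. An $H$-smooth family extends to $\C^n$ with the same bounds, and convolution preserves these bounds. Hence $f$ is oscillating, by \eqref{eq:moment}. Thus $f$ is a packet.

\smallskip\noindent\emph{Step 2: decomposition of $a$.} Fix a Schwartz function $\theta$ on $\C$ whose Fourier transform equals $1$ near $0$. Let $\ell$ be a power of $2$ with $h^{1+\eta}\le\ell\le1$. Let $a_\ell$ be given by \eqref{eq:conv}, with all $\theta_i=\theta$ and with $\mu_i=\mu_i(\ell)=\min(\ell,\tau_i')$. For the smallest $\ell$, the difference $a-a_\ell$ is negligible by Taylor's formula. So, up to a negligible error,
$$a=a_1+\sum_{\ell<1}(a_\ell-a_{2\ell}).$$
Changing one factor at a time, we write $a_\ell-a_{2\ell}$ as a sum of terms $b$, one for each $i$ with $\ell<\tau_i'$. Each $b$ has the form \eqref{eq:conv} with scales $\mu(\ell)$, and its $i$th factor comes from $\theta(\zeta)-\frac14\theta(\zeta/2)$. The Fourier transform of this function vanishes near $0$. So for every $k$ it equals $\partial_\zeta^k$ of a Schwartz function. That is,
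$$b=(\ell\,\partial/\partial w_i)^kb_k,$$
where $b_k$ is again of the form \eqref{eq:conv} with scales $\mu(\ell)$.

\smallskip\noindent\emph{Step 3: summation.} Let $\nu$ be the vector of length $r=h^{-2\eta}\ell$ along the positive $i$th axis. Then $H\le r\le h^{4\eta}\tau_i$ and $\ell\,\partial/\partial w_i=h^{2\eta}\bar Y$. Also $b_k$ is negligible outside $\BB(z,r)$. So Proposition \ref{prop:long} applies to $b$. Together with Proposition \ref{prop:packet} and Lemma \ref{lem:chain}, it shows that $A'b$ is $\Oh$ in $L^2$ outside
$$\big(z+h^{-6\eta}B(z,h)\big)\cap\BB(z,3r)\subset\{w\,:\,|w_j-z_j|\le Ch^{-12\eta}\mu_j(\ell)\text{ for all }j\}.$$
By the Cauchy--Schwarz inequality, \eqref{eq:gain} and \eqref{eq:young}, $\|A'b\|_{L^1}\le Ch^{-12n\eta}H^\gamma$. The same bound holds for $a_1$. There $\mu_j=\tau_j'$, so Proposition \ref{prop:long} is not needed. Since there are $O(L)$ terms in all, the proposition follows.
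\end{proof}

\subsection{Conclusion}

It remains to prove (c), since the rest of (b) is the case $\gamma=0$. Define $Q_hG(z)=\int G\,a_{z,h}$, coefficientwise. By \eqref{eq:size} and \eqref{eq:moment}, $G=\sum_hQ_hG$. The convergence is uniform if $G$ is smooth, and in $L^2$ if $G\in L^2$. The operator $Q_hA$ has the smooth kernel $\overline{A^*a_{z,h}(w)}$, so it is defined on $L^1$. Proposition \ref{prop:L1} says that
\begin{equation}\label{eq:Linfty}
\|Q_hA\|_{L^\infty\to L^\infty}+\|Q_hA^*\|_{L^\infty\to L^\infty}\le Ch^{\gamma-C\eta}.
\end{equation}

To bound $Q_hA$ on $L^1$, let $\|g\|_{L^\infty}\le1$. Then $Q_h^*g=\int_\Omega g(z)a_{z,h}\,dV(z)$ is bounded, $h$-smooth and oscillating. So $G=A^*Q_h^*g$ is $h$-smooth and oscillating. Expand $G=\sum_{h'}Q_{h'}G$. The terms with $h'\ge H$ contribute $\Oh$, because $a_{z,h'}$ is then $H$-smooth. The terms with $h'\le h^2$ contribute $\Oh$, by \eqref{eq:moment}. Each of the remaining $O(L)$ terms is at most $CH^\gamma h^{-C\eta}$, by \eqref{eq:Linfty}. Thus $\|G\|_{L^\infty}\le Ch^{\gamma-C\eta}$. By duality and interpolation,
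$$\|Q_hA\|_{L^p\to L^p}\le Ch^{\gamma-C\eta},\qquad1\le p\le\infty.$$

Finally, let $\|f\|_{W^{s,p}}=1$. The approximation $f_H$ is $H$-smooth, so $Q_hAf_H=\Oh$. Since $\|f-f_H\|_{L^p}\le CH^s$, we get $\|Q_hAf\|_{L^p}\le Ch^{s+\gamma-C\eta}$. The family $Q_hAf$ is $h$-smooth, by \eqref{eq:size} and \eqref{eq:BS} applied to its kernel. So \eqref{eq:bern} gives
$$\|Q_hAf\|_{W^{\sigma,p}}\le Ch^{s+\gamma-\sigma-C\eta}.$$
If $\sigma<s+\gamma$ and $\eta$ is small enough, the series $\sum_hQ_hAf$ converges in $W^{\sigma,p}$. Its sum is $Af$ whenever $f\in L^2$. The Main Theorem is proved. \qed

\section{Appendix}

We show that the loss in the Main Theorem is necessary. Let $\chi$ be a smooth nonnegative convex function on $\R$ that vanishes exactly on $(-\infty,1]$. Then
$$\Omega=\{(z',z_n)\in\C^{n-1}\times\C\,:\,\chi(|z'|^2)+|z_n|^2<1\}$$
is a smoothly bounded convex domain.

\begin{claim}
On this domain, neither $P_0$ nor $\Sz$ is bounded on $W^{s,\infty}$ for any $s\ge0$.
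\end{claim}

\begin{proof}
Let $\BB'$ be the unit ball of $\C^{n-1}$, and let $P'$ be its Bergman projection. For $\phi\in C_c^\infty(\BB')$ put $f_k=\phi(z')z_n^k$. Once $k$ is large in terms of $\phi$, we have $\|f_k\|_{W^{s,\infty}}\le Ck^s\|\phi\|_{L^\infty}$, with $C$ independent of $\phi$.

The monomials form an orthogonal basis of both the Bergman space and the Hardy space. So either projection sends $f_k$ to $g_k(z')z_n^k$, where
$$g_k(z')=\sum_\alpha z'^\alpha\,\frac{\int_{\BB'}\phi(\zeta)\bar\zeta^\alpha\,dV}{\int_{\{R>0\}}|\zeta^\alpha|^2m_k(\zeta)\,dV}.$$
Here $R=(1-\chi(|\zeta|^2))_+^{1/2}$. The weight is $m_k=R^{2k+2}$ for $P_0$, and $m_k=R^{2k+1}(1+|\nabla R|^2)^{1/2}$ for $\Sz$. In both cases $m_k$ is integrable and decreases to the indicator function of $\overline{\BB'}$. By dominated convergence, $g_k\to P'\phi$ pointwise on $\BB'$.

For $z'\in\BB'$ the circle $\{z'\}\times\{|z_n|=1\}$ lies in $\partial\Omega$. Hence $\|g_kz_n^k\|_{W^{s,\infty}}\ge ck^s|g_k(z')|$. Boundedness of the projection on $W^{s,\infty}$ would therefore give $\|P'\phi\|_{L^\infty}\le C\|\phi\|_{L^\infty}$ for all such $\phi$. This is false, since $\int_{\BB'}|1-z'\cdot\bar\zeta|^{-n}\,dV(\zeta)\to\infty$ as $|z'|\to1$.
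\end{proof}

\end{document}
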